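\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newcommand{\D}{\mathcal D^\alpha}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\id}{\mathrm{id}}

\title{Instability of Non-Uniformly Hyperbolic SRB Measures\\ in the $C^{1+\alpha}$ Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a smooth area-contracting embedding of a compact planar domain. Let $\mu$ be an SRB measure whose support is enclosed by finitely many stable and unstable arcs of saddles related to $\mu$. We show that if the support has no dominated splitting, then $f$ is a $C^{1+\alpha}$-limit of maps with homoclinic tangencies, and of open sets of maps in which a sink destroys the SRB measure. The exponent $\alpha>0$ is explicit. The Jacobian need not be small, and no rate of recurrence is assumed. It follows that for a $C^{1+\alpha}$-generic map every enclosed SRB measure lives on a uniformly hyperbolic attractor, and that on the disc there are none.
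\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Overview of Main Results}

This paper concerns the stability of SRB measures of dissipative maps of the plane, in a topology strong enough for Pesin theory to hold. We first fix the setting.

\subsection{SRB Measures}
Let $S\subset\mathbb R^2$ be a compact connected surface with smooth boundary. Fix $L>1$ and $b\in(L^{-2},1)$, and put
$$a:=\frac{|\log b|}{\log L}\in(0,2),\qquad \alpha_0:=10^{-6}a^4 .$$
For $\alpha\in(0,1)$, let $\D$ be the set of injective maps $f:S\to\inte S$ in the $C^{1+\alpha}$-closure of $C^\infty(S,\mathbb R^2)$ such that
$$\max|\det Df|<b,\qquad \mathrm{Lip}(f)<L,\qquad \mathrm{Lip}(f^{-1})<L .$$
This is an open subset of a separable Banach space, so it is a Baire space. It contains every $C^{1+\beta}$ map, $\beta>\alpha$, which satisfies these bounds. ``Smooth'' always means $C^\infty$.

By an \emph{SRB measure} we mean an ergodic invariant probability measure with a positive Lyapunov exponent and absolutely continuous conditional measures on unstable manifolds. Since area is contracted, such a measure is hyperbolic. It describes the statistics of a set of orbits of positive area.

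\subsection{The Problem}
Ben Ovadia \cite{BO} proved that a $C^{1+\beta}$ diffeomorphism has a hyperbolic SRB measure exactly when it satisfies a \emph{leaf condition}: some unstable leaf carries positive volume of points which return to a Pesin set with positive frequency. He proposed this condition as a tool for studying whether the existence of SRB measures is stable or generic. Further existence criteria appear in \cite{CLP,Bu,BOB}. All of them concern one given map.

SRB measures of uniformly hyperbolic attractors persist under perturbation. Those of the H\'enon family \cite{BC,BY} are obtained by excluding parameters. This suggests the following question.
\begin{quote}
Can an SRB measure of a surface diffeomorphism survive all small perturbations without being uniformly hyperbolic?
\end{quote}
Palis' conjecture \cite{Pa} that surface diffeomorphisms are approximated by hyperbolic ones or by ones with homoclinic tangencies suggests that it cannot. That conjecture is known in the $C^1$ topology \cite{PS}. It is open in the topologies in which the theory of hyperbolic SRB measures is set.

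\subsection{Main Results}
\begin{definition}\label{enclosed}
A \emph{saddle set} is a finite union $O$ of hyperbolic periodic saddle orbits which are pairwise homoclinically related. An \emph{$O$-polygon} is a compact subsurface of $\inte S$ with corners, bounded by finitely many compact arcs of $W^u(O)$ and $W^s(O)$ which meet transversally at the corners. These arcs are its \emph{unstable} and \emph{stable sides}. An \emph{$O$-region} is a finite union of $O$-polygons.

An SRB measure $\mu$ is \emph{related} to $O$ if, for $\mu$-a.e.\ $x$, $W^u(x)$ crosses $W^s(O)$ and $W^s(x)$ crosses $W^u(O)$ transversally. It is \emph{enclosed} if it is related to some $O$ and $\supp\mu$ lies in an $O$-region.
\end{definition}

Every SRB measure is related to some saddle set \cite{Ka}, and then $\supp\mu\subset\overline{W^u(O)}$. So $\mu$ is enclosed as soon as $W^u(O)$ lies in an $O$-region. The model is the orientation-reversing H\'enon attractor of \cite{BC}. There the first loop of the invariant manifolds of the fixed point bounds a polygon, and finitely many of its images cover the attractor (compare \cite{BV}).

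A compact invariant set has a \emph{dominated splitting} if its tangent bundle is a sum $E\oplus F$ of continuous invariant line bundles with $\|Df^n|_E\|\le\frac12\|Df^n|_F\|$ for some $n\ge1$. Throughout, $0<\alpha<\alpha_0$.

\begin{mainthm}\label{A}
Let $f\in\D$ be smooth. Let $\mu$ be an enclosed SRB measure, with saddle set $O$, whose support has no dominated splitting. Then every neighborhood of $f$ in $\D$ contains:
\begin{enumerate}
\item a smooth map for which an orbit in the continuation of $O$ has a homoclinic tangency;
\item a non-empty open set of maps for which $W^u(O)$ meets the basin of a sink. These maps have no SRB measure related to $O$.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{B}
There is a residual set of $f\in\D$ for which the support of every enclosed SRB measure is a uniformly hyperbolic attractor.
\end{mainthm}

\begin{maincor}\label{C}
Let $S$ be a disc. Then the conclusions of Theorem \ref{A} hold for every smooth $f\in\D$ and every enclosed SRB measure of $f$. A generic $f\in\D$ has no enclosed SRB measure.
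\end{maincor}

These results answer the question above only in part. The exponent $\alpha$ is small and depends on $L$ and $b$, and we obtain nothing in the $C^2$ topology. We also do not know whether the enclosure hypothesis can be dropped.

\subsection{Comparison to Other Results in the Literature}
In the $C^1$ topology, Ma\~n\'e \cite{Ma} and Pujals and Sambarino \cite{PS} turn a lack of domination into sinks, sources or tangencies. They change the derivative along an orbit inside arbitrarily small discs. Such perturbations are not small in any $C^{1+\alpha}$ norm.

In higher regularity, the closest result known to us is due to Ures \cite{Ur}. He showed that the H\'enon-like attractors constructed by the method of Benedicks and Carleson are smoothly approximated by homoclinic tangencies. His topology is stronger than ours, but his theorem needs a very small Jacobian and the control of critical orbits which that construction supplies. Theorem \ref{A} allows any $b<1$ and assumes nothing about critical orbits.

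For interval maps, hyperbolicity is smoothly dense \cite{KSS}. For moderately dissipative complex H\'enon maps, tangencies are dense in the bifurcation locus \cite{DL}. Crovisier and Pujals \cite{CP1} proved a closing lemma for strongly dissipative maps of the disc, which does not perturb the map.

We borrow several ideas. The use of area contraction to bring $W^u(O)$ close to every point of the attractor comes from \cite{BC,BV}. The reversing points of \S\ref{sec:rev} are finite-time relatives of the critical points of Pujals and Rodriguez Hertz \cite{PRH} (see also \cite{CP2}). The final rotation follows \cite{Ma,PS}, and the passage from tangencies to sinks follows \cite{Ne,PT}. Definition \ref{ML} is modelled on the leaf condition of \cite{BO} and the measured disks of \cite{BOB}. The main new steps are the polynomial isolation of Proposition \ref{isolated} and the connecting lemma, Proposition \ref{connect}.

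\subsection{An Overview of the Proof}
Rotating the derivative by an angle $\theta$ inside a disc of radius $\delta$ costs about $\theta\delta^{-\alpha}$ in the $C^{1+\alpha}$ norm. So we need a homoclinic orbit which can be made tangent by rotations of size $\theta$, at points whose distance from the rest of the orbit is at least a \emph{fixed power} of $\theta$. We build its future and its past separately.

\medskip\noindent\textbf{Step 1: A closed leaf condition.} We express the SRB property as a countable union of closed conditions. Each of them implies, by area contraction and Kac's lemma, that every disc of radius $r$ centered on the support contains a point which reaches a fixed arc of $W^s(O)$ in time polynomial in $1/r$.

\medskip\noindent\textbf{Step 2: Reversing points.} If there is no domination, then for arbitrarily large $N$ there is a point at which \emph{every} vector has exponential normalized growth on some time interval inside $[0,N]$. This property persists on a disc of exponentially small radius.

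\medskip\noindent\textbf{Step 3: An isolated future.} We start in that disc, at the point given by Step 1, and repeatedly jump to a later point of the orbit which is very close to the current one. The number of jumps is polynomially bounded, so we never leave the disc. We end at a reversing point of $W^s(O)$ which its own future does not approach.

\medskip\noindent\textbf{Step 4: A short past.} The images of a small disc around this point cover only a tiny fraction of the disc, and this set of returns is unchanged by perturbations supported in the disc. This lets us push the point out of an image of the enclosing region. On its way out it meets $W^u(O)$. The resulting past has length $O(N)$, which makes it isolated too.

\medskip\noindent\textbf{Step 5: Tangencies, sinks and genericity.} Two exponentially small rotations give a tangency. Flattening the tangency gives a sink which attracts part of $W^u(O)$. This violates the leaf condition, and Baire's theorem finishes the proof.

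\medskip\noindent\textbf{A road map to the proof:} Step 1 is in Propositions \ref{closed} and \ref{short}, Step 2 in Proposition \ref{reversing}, Step 3 in Proposition \ref{isolated}, and Step 4 in Proposition \ref{connect}. Step 5 occupies \S\ref{sec:tan} and \S\ref{sec:gen}.

\subsection{Notation}
\begin{enumerate}
\item $C,c$ are positive constants. They may depend on $f$ and on the frame of Definition \ref{frame}, but not on $n,m,N,r$ or $\delta$.
\item $A_n(x):=|\det Df^n(x)|^{-1/2}Df^n(x)$ is the normalized derivative. We have $|\det A_n|=1$, $\|A_n\|=\|A_n^{-1}\|\le L^{|n|}$, and $\|Df^n\|\le b^{n/2}\|A_n\|$ for $n\ge0$.
\item $B(x,r)$ is an open disc. The function $\chi$ is smooth, is supported in $B(0,1)$, and equals $1$ on $B(0,\frac12)$.
\item $\|\cdot\|_{1+\alpha}$ is the $C^{1+\alpha}$ norm. For a fixed smooth $f$ and $h$ near the identity, $\|f\circ h-f\|_{1+\alpha}\le C\|h-\id\|_{1+\alpha}$.
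\end{enumerate}
We often use that the stable multiplier of a saddle of period $q$ has modulus less than $b^q$.

\section{A Closed Leaf Condition}\label{sec:leaf}

\subsection{Frames and Measured Leaves}
\begin{definition}\label{frame}
A \emph{frame} for $f$ consists of a saddle set $O$, an $O$-region $Z$, an integer $K\ge1$, an affine embedding $\varphi:[-2,2]^2\to\inte S$ with rational coefficients, and an arc $\Sigma\subset W^s(O)$ of the form
$$\Sigma=\varphi\{(\xi(t),t):|t|\le2\},\qquad |\xi|<1,\quad|\xi'|<1 .$$
A \emph{horizontal curve} is the $\varphi$-image $\eta$ of the graph of a $\frac12$-Lipschitz function $[-2,2]\to[-1,1]$. We let $\lambda_\eta$ be the image on $\eta$ of normalized Lebesgue measure on $[-2,2]$.
\end{definition}

Each horizontal curve meets $\Sigma$ exactly once, at an angle bounded away from zero. For $g$ which is $C^1$-close to $f$, the objects $O,Z,\Sigma$ have continuations, and each polygon of $Z$ moves by an isotopy. We write $Z_g$ for the continuation of $Z$ and usually keep the same letters for the rest.

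\begin{definition}\label{ML}
The map $f$ satisfies the \emph{measured leaf condition} for a frame if there are an invariant probability $\mu$ with $\supp\mu\subset Z$, and a probability $\pi$ on the compact space of horizontal curves, such that:
\begin{enumerate}
\item for all $\eta\in\supp\pi$ and $n\ge0$, we have $\eta\subset f^n(S)$ and $\diam f^{-n}(\eta)\le Ke^{-n/K}$;
\item $\int\lambda_\eta\,d\pi(\eta)\le K\mu$.
\end{enumerate}
\end{definition}

\begin{prop}\label{closed}
There is a countable family of open sets $U\subset\D$, each with a frame that has a continuation over $U$, such that the following hold.
\begin{enumerate}
\item The set $F\subset U$ of maps which satisfy the measured leaf condition is closed in $U$.
\item If $\mu$ is an enclosed SRB measure of $f\in\D$, with saddle set $O$, then for some member of the family $f\in U$ and Definition \ref{ML} holds with this $\mu$ and this $O$.
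\end{enumerate}
\end{prop}

\begin{proof}
A given map has only countably many frames, because it has countably many hyperbolic periodic points and transverse intersections of their invariant manifolds. Take a countable base of balls $U$ of $\D$, and use those frames of the center of $U$ which have a continuation over $U$. Every frame of every map then occurs in the family.

(1) Let $f_k\to f$ in $U$, with measures $\mu_k,\pi_k$. Pass to weak limits $\mu,\pi$. Invariance, the inclusion $\supp\mu\subset Z$, and both conditions of Definition \ref{ML} pass to the limit.

(2) The conditional measures of $\mu$ have positive continuous densities on almost every unstable manifold \cite{LS,BP}. Almost every unstable manifold crosses $W^s(O)$ transversally, so it contains a horizontal curve for one of the countably many pairs $(\varphi,\Sigma)$. Hence, for one such pair, the horizontal curves contained in unstable manifolds fill a set of positive measure.

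These curves are pairwise disjoint, and each is contracted exponentially in the past. Keep a compact subfamily of positive measure on which the contraction is uniform and the conditional densities are uniformly bounded below. Let $\pi$ be the normalized quotient measure on this subfamily, and take $K$ large.
\end{proof}

\subsection{Short Connections to $W^s(O)$}
In the rest of this section $f\in\D$ satisfies the measured leaf condition. Put
$$\Lambda:=\supp\mu,\qquad \mathcal H:=\bigcup_{\eta\in\supp\pi}\eta .$$
Then $\mathcal H$ is a compact subset of $\Lambda$. Let $\gamma$ be a finite union of compact arcs of $W^u(O)$ which contains the local unstable manifolds of $O$ and all unstable sides of $Z$.

\begin{lemma}\label{density}
\begin{enumerate}
\item For all $y\in\Lambda$ and $n\ge0$, $\dist(y,f^n(\gamma))\le Cb^{n/2}$.
\item For all $z\in\gamma$ and $k\ge0$, there is $k'\in[k,k+C]$ such that $\dist(z,f^{k'}(\eta))\le Cb^k$ for every horizontal curve $\eta$.
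\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $y\in f^n(Z)$ and $\area f^n(Z)\le Cb^n$. So $y$ is within $Cb^{n/2}$ of the $f^n$-image of a side of $Z$. The images of the unstable sides lie in $f^n(\gamma)$. The images of the stable sides lie within $Cb^n$ of $O$, and $O\subset f^n(\gamma)$.

(2) This is the inclination lemma with its rate. Horizontal curves cross $\Sigma$ uniformly transversally, and the orbits of $O$ are homoclinically related. So after a bounded number of iterates they cross the local stable manifold of each orbit of $O$, again uniformly transversally. The graph transform then brings them to the local unstable manifolds at the rate of the stable multiplier. A bounded number of further iterates covers $\gamma$.
\end{proof}

\begin{prop}\label{short}
For all small $r>0$ and all $y\in\Lambda$, there are $y'\in\Lambda$ and an integer $0\le m\le r^{-13/a^2}$ such that $|y'-y|\le2r$ and $f^m(y')\in\Sigma$.
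\end{prop}

\begin{proof}
We first bound the mass of $B(y,r)$ from below. By Lemma \ref{density}(1), there are $n$ with $L^n\le Cr^{-2/a}$ and $z\in\gamma$ such that $|f^n(z)-y|\le r/4$. By Lemma \ref{density}(2), there is $k'$ with $L^{k'}\le Cr^{-(1+2/a)/a}$ such that $f^{k'}(\eta)$ passes within $rL^{-n}/4$ of $z$, for every horizontal $\eta$.

Put $n':=n+k'$. Every horizontal curve then has a subarc of $\lambda_\eta$-measure at least
$$c\,rL^{-n'}\ge c\,r^{1+3/a+2/a^2}$$
which $f^{n'}$ maps into $B(y,r)$. Since $a<2$, the last exponent is less than $12/a^2$. So, for small $r$, the set $E:=\mathcal H\cap f^{-n'}(B(y,r))$ satisfies
$$\mu(E)\ge r^{12/a^2}.$$

Next we find a point of $E$ which comes back to $\mathcal H$. Let $T:=n'+\lceil K\log(K/r)\rceil$, so that $T=O(\log(1/r))$, and let $t:=\lceil 2Tr^{-12/a^2}\rceil$. By Kac's lemma, the points of $\mathcal H$ whose first return time exceeds $t$ have measure at most $1/t$. If $x\in\mathcal H$ does not visit $\mathcal H$ during $[T,T+t]$, then its last visit before time $T$ is to such a point. So these $x$ have measure at most $T/t<\mu(E)$.

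Hence there are $x\in E$, $j\in[T,T+t]$ and $\eta\in\supp\pi$ with $f^j(x)\in\eta$. Let $z'$ be the point of $\eta\cap\Sigma$, and put $m:=j-n'$ and $y':=f^{-m}(z')\in\Lambda$. Then $|y'-f^{n'}(x)|\le Ke^{-m/K}\le r$. Also $m\le T+t\le r^{-13/a^2}$ for small $r$.
\end{proof}

\begin{cor}\label{structure}
$\Lambda=\overline{W^u(O)}$, the set $W^s(O)\cap\Lambda$ is dense in $\Lambda$, and $f|_\Lambda$ is chain recurrent. In particular, $W^u(O)$ does not meet the basin of a sink.
\end{cor}

\begin{proof}
Lemma \ref{density}(1) gives $\Lambda\subset\overline{W^u(O)}$. Lemma \ref{density}(2) and $\mathcal H\subset\Lambda$ give $\gamma\subset\Lambda$, hence $W^u(O)\subset\Lambda$. Density is Proposition \ref{short}, and chain recurrence follows from Poincar\'e recurrence. The basin of a sink is open and disjoint from $W^s(O)$, so it is disjoint from $\Lambda$.
\end{proof}

\section{Reversing Points}\label{sec:rev}

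In this section $f\in\D$ is smooth and satisfies the measured leaf condition. Put $\Theta_N:=b^{-N/80}$.

\begin{definition}
A point $x$ is \emph{$(N,\Theta)$-reversing} if for every vector $v\ne0$ there are $0\le i<j\le N$ with $|A_j(x)v|\ge\Theta|A_i(x)v|$.
\end{definition}

Roughly, the normalized derivative builds up expansion and then undoes it, so that even the most contracted vector has to grow at some stage.

\subsection{Existence}
\begin{prop}\label{reversing}
If $\Lambda$ has no dominated splitting, then for arbitrarily large $N$ it contains an $(N,\Theta_N)$-reversing point.
\end{prop}

We use the following theorem of Sacker--Sell \cite{SS} and Selgrade \cite{Se}. \emph{A continuous linear cocycle over a chain recurrent homeomorphism of a compact metric space is uniformly hyperbolic if no non-zero vector has a bounded two-sided orbit.} The stable and unstable bundles then have locally constant dimensions.

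\begin{proof}
Suppose that for all large $N$ no point of $\Lambda$ is $(N,\Theta_N)$-reversing.

\medskip\noindent\underline{Part 1:} For all $x\in\Lambda$ and $0\le k\le m$,
\begin{equation}\label{AM}
\|A_k(x)\|\,\|A_{m-k}(f^kx)\|\le Cb^{-m/16}\|A_m(x)\| .
\end{equation}

We may assume that $m$ is large. Put $\Theta:=\Theta_m$. There is a unit vector $v$ whose iterates $v_i:=A_i(x)v$ satisfy $|v_j|\le\Theta|v_i|$ for $0\le i\le j\le m$. In orthonormal bases with first vector $v_i/|v_i|$, the matrix $A_1(f^ix)$ is upper triangular. Its diagonal entries are $|v_{i+1}|/|v_i|$ and $\pm|v_i|/|v_{i+1}|$, and its corner entry is at most $L$ in modulus.

So for $0\le k\le l\le m$, the corner entry of $A_{l-k}(f^kx)$ is at most
$$L\sum_{i=k}^{l-1}\frac{|v_l|}{|v_{i+1}|}\cdot\frac{|v_k|}{|v_i|}\le Lm\,\Theta^2\frac{|v_k|}{|v_l|}.$$
Both diagonal entries are at most $\Theta^2|v_k|/|v_l|$. Therefore $\|A_{l-k}(f^kx)\|\le(Lm+2)\Theta^2|v_k|/|v_l|$. Applying this to the intervals $[0,k]$ and $[k,m]$, we bound the left side of \eqref{AM} by $(Lm+2)^2b^{-m/20}/|v_m|$. Since $1/|v_m|\le\|A_m(x)\|$, this proves \eqref{AM}.

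Determinants are multiplicative, so \eqref{AM} also holds with $Df^n$ in place of $A_n$.

\medskip\noindent\underline{Part 2:} For every $x\in\Lambda$, $\|A_n(x)\|\ge b^{-n/4}$ for infinitely many $n>0$.

Suppose this fails for $x$. Then $D_n:=\|Df^n(x)\|\le C_xb^{n/4}$. Let $|x'-x|\le r$ and $e_n:=f^n(x')-f^n(x)$. We claim that if $r$ is small, then $|e_n|\le2rb^{-n/16}D_n$ for all $n$.

Assume this for all $k<m$. Then $e_{k+1}=Df(f^kx)e_k+O(|e_k|^2)$ for these $k$. By \eqref{AM},
$$|e_m|\le D_m\Big(r+Cb^{-m/16}\sum_{k<m}\frac{|e_k|^2}{D_{k+1}}\Big).$$
Since $D_{k+1}\ge D_k/L$, the sum is at most $4Lr^2\sum_kb^{-k/8}D_k\le CC_xr^2$. This closes the induction for small $r$.

It follows that $\diam f^n(B(x,r))\to0$. But $B(x,r)$ meets $W^s(O)$ by Corollary \ref{structure}. By the inclination lemma, the diameters of its images are bounded below. This is a contradiction.

\medskip\noindent\underline{Part 3:} Consider the cocycle $b^{n/12}A_n$ over $\Lambda$. Suppose that it is uniformly hyperbolic. On $O$ the exponents of $A_n$ have modulus greater than $\frac12|\log b|$, so there both bundles are lines. By invariance and local constancy they are lines on $W^u(O)$, and hence on $\Lambda$. This is a dominated splitting, contrary to assumption.

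So there are $x\in\Lambda$ and a unit vector $v$ such that, for all $n>0$,
$$|A_{-n}(x)v|\le Cb^{n/12},\qquad |A_n(x)v|\le Cb^{-n/12}.$$
Take a large $n$ as in Part 2, and put $P:=A_n(f^{-n}x)$ and $P':=A_n(x)$. Then $\|P'\|\ge b^{-n/4}$ and $\|P\|\ge1/|P^{-1}v|\ge cb^{-n/12}$.

For a unit vector $w$, the component of $Pw$ along $v$ is at most $\|P\|$. Its component orthogonal to $v$ is $|\det(v,Pw)|=|\det(P^{-1}v,w)|\le Cb^{n/12}$. Hence
$$\frac{\|P'P\|}{\|P'\|\,\|P\|}\le\frac{Cb^{-n/12}}{\|P'\|}+\frac{Cb^{n/12}}{\|P\|}\le Cb^{n/6}.$$
By \eqref{AM} with $m=2n$, the same ratio is at least $cb^{n/8}$. This is impossible for large $n$.
\end{proof}

\subsection{Reversing Points with an Isolated Future}
\begin{prop}\label{isolated}
Suppose that $\Lambda$ has no dominated splitting. For arbitrarily large $N$ there is an $(N,\frac12\Theta_N)$-reversing point $y\in\Lambda\cap W^s(O)$ such that, with $\delta:=L^{-85N/a^2}$,
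\begin{equation}\label{iso}
\dist(y,O)\ge\delta\qquad\text{and}\qquad|f^k(y)-y|>\delta\ \text{ for all }k\ge1 .
\end{equation}
\end{prop}

\begin{proof}
Let $x\in\Lambda$ be $(N,\Theta_N)$-reversing with $N$ large. Put $r:=L^{-5N}$, so that $\delta=r^{17/a^2}$. If $|x'-x|\le4r$ and $j\le N$, then $\|A_j(x')-A_j(x)\|\le CNL^{2N}r$. On the other hand $|A_j(x)v|\ge L^{-N}|v|$. The relative error tends to zero as $N\to\infty$, so every such $x'$ is $(N,\frac12\Theta_N)$-reversing.

Let $\Sigma^+:=O\cup\bigcup_{j\ge0}f^j(\Sigma)$. At a point of $\Sigma^+$, the vector $s$ tangent to $W^s(O)$ satisfies $|A_js|\le C|A_is|$ for all $0\le i\le j$. So for large $N$ no point of $\Sigma^+$ is $(N,\frac12\Theta_N)$-reversing. Thus
\begin{equation}\label{tail}
\dist(x,\Sigma^+)\ge4r .
\end{equation}

Take $y'$ and $m\le r^{-13/a^2}$ from Proposition \ref{short}, with $|y'-x|\le2r$. Put $t_0:=0$. Given $t_k$, choose $t_{k+1}>t_k$ with $|f^{t_{k+1}}(y')-f^{t_k}(y')|\le\delta$, if there is such a time.

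Since $m\delta\le r^{4/a^2}\le r$, the point $f^{t_k}(y')$ is within $3r$ of $x$ as long as $k\le m$. By \eqref{tail} it is not in $\Sigma^+$, so $k\le t_k<m$. The process therefore stops at some $k<m$. The point $y:=f^{t_k}(y')$ is $(N,\frac12\Theta_N)$-reversing and satisfies the second condition in \eqref{iso}. The first condition follows from \eqref{tail}, since $\delta\le r$.
\end{proof}

\section{A Connecting Lemma}\label{sec:con}

The next proposition gives the point $y$ a past in $W^u(O)$ of length $O(\log(1/\delta))$, without changing its future. It uses only area contraction and the enclosing region.

\begin{prop}\label{connect}
Let $f\in\D$ be smooth, let $Z$ be an $O$-region, and let $\Lambda\subset Z$ be compact and invariant. Let $\delta$ be small, let $y\in\Lambda\cap W^s(O)$ satisfy \eqref{iso}, and put $n:=\lceil6\log(1/\delta)/|\log b|\rceil$. Then there are a smooth diffeomorphism $h$ supported in $B(y,\delta^2)$ and a point $z\in B(y,\delta^2/4)$ such that:
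\begin{enumerate}
\item $\|h-\id\|_{1+\alpha}\le C\delta^{a/3-2\alpha}$;
\item $h$ is a translation on $B(y,\delta^2/2)$, and $h(z)=y$;
\item for $g:=f\circ h$, the point $z$ lies in the $g^n$-image of an unstable side of $Z_g$.
\end{enumerate}
\end{prop}

The exponent $a/3-2\alpha$ is positive, because $\alpha_0<a/6$.

\begin{proof}
Put $\rho:=\delta^2$, $B:=B(y,\rho)$ and $d:=\rho\delta^{a/3}$.

\medskip\noindent\underline{Part 1:} We choose a target point. Let
$$R:=B\cap\bigcup_{k\ge1}f^k(B).$$
If $f^k(B)$ meets $B$, then $\delta<|f^k(y)-y|\le2L^k\rho$. So $L^k>1/(2\delta)$, which gives $b^k\le(2\delta)^a$. Summing over $k$, we get $\area R\le C\delta^a\rho^2=o(d^2)$ as $\delta\to0$.

Also $\area f^n(Z)\le Cb^n\le C\delta^6=o(d^2)$, because $4+2a/3<6$. Finally, $W^u(O)$ has zero area. So we can choose
$$w\in B(y,d)\setminus\big(R\cup f^n(Z)\cup W^u(O)\big).$$
For $t\in[0,1]$ define
$$h_t(x):=x+t\,\chi\Big(\frac{x-y}{\rho}\Big)(y-w),\qquad g_t:=f\circ h_t,\qquad z_t:=y+t(w-y).$$
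Then $\|h_t-\id\|_{1+\alpha}\le Cd\rho^{-1-\alpha}=C\delta^{a/3-2\alpha}$. Each $h_t$ is a diffeomorphism which preserves $B$, and $h_t(z_t)=y$. The disc $B$ is at distance at least $\delta/2$ from $O$, so $O$ is a saddle set of every $g_t$. Write $Z_t:=Z_{g_t}$.

\medskip\noindent\underline{Part 2:} For every $t$, we have $w\notin g_t^n(Z_t)$.

This holds for $t=0$. The polygons of $g_t^n(Z_t)$ move by isotopies, so it is enough to show that $w$ never lies on the $g_t^n$-image of a side of $Z_t$.

The images of the stable sides lie within $Cb^n\le C\delta^6$ of $O$, uniformly in $t$. So they miss $B$.

Suppose that $w$ lies on the image of an unstable side. Then its backward $g_t$-orbit is defined and converges to $O$. Now $g_t^{-1}=h_t^{-1}\circ f^{-1}$, and $w\notin f^k(B)$ for all $k\ge1$. By induction on $k$, we get $g_t^{-k}(w)=f^{-k}(w)\notin B$. So $w$ lies in the unstable manifold of $O$ for $f$, which was excluded.

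\medskip\noindent\underline{Part 3:} We have $z_0=y\in\Lambda\subset g_0^n(Z_0)$, while $z_1=w\notin g_1^n(Z_1)$. So for some $t$ the point $z_t$ lies on the $g_t^n$-image of a side of $Z_t$. Since $z_t\in B$, this side is unstable. Take $h:=h_t$ and $z:=z_t$.
\end{proof}

\section{Homoclinic Tangencies and Sinks}\label{sec:tan}

\subsection{Creating a Tangency}
\begin{thm}\label{tangency}
Let $f\in\D$ be smooth and satisfy the measured leaf condition. Suppose that $\Lambda$ has no dominated splitting. Then $f$ is a limit in $\D$ of smooth maps for which an orbit of $O$ has a homoclinic tangency.
\end{thm}

\begin{proof}
Take $N$, $y$ and $\delta$ from Proposition \ref{isolated}. Take $n$, $g=f\circ h$ and $z$ from Proposition \ref{connect}. As $N\to\infty$ we have $g\to f$ in $\D$.

Write $z_j:=g^j(z)$ for $j\in\mathbb Z$. By \eqref{iso}, the future of $y$ avoids the support of $h$. So $z_j=f^j(y)$ for $j\ge1$, and $Dg^j(z)=Df^j(y)$ for $j\ge0$. Thus $z\in W^u(O)\cap W^s(O)$ for $g$, and $z$ is $(N,\frac12\Theta_N)$-reversing for $g$.

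\medskip\noindent\underline{Part 1:} Put $\delta':=\delta^{15/a}$. If $N$ is large and $0\le i\le N$, then $z_i$ is at distance at least $3\delta'$ from $O$ and from every $z_j$ with $j\ne i$.

We have $\dist(z_0,O)\ge\delta/2$, so $\dist(z_k,O)\ge L^{-|k|}\delta/2$ for all $k$. For $j>i$, \eqref{iso} gives
$$|z_i-z_j|\ge L^{-N}|z_0-z_{j-i}|\ge L^{-N}\delta/2 .$$

Now let $j<i$. By Proposition \ref{connect}(3), there is $m\le n+C$ such that $z_{-m}$ lies in a fixed small local unstable manifold of $O$. Backward iteration contracts this manifold towards $O$. So $|z_{-m}-z_{-m-k}|\ge c\,\dist(z_{-m},O)$ for all $k\ge1$, with $c$ uniform in a $C^1$-neighborhood of $f$. Taking $k=i-j$, we get
$$|z_i-z_j|\ge L^{-N-m}|z_{-m}-z_{-m-k}|\ge c\,\delta L^{-N-2m}.$$

Here $L^m\le C\delta^{-6/a}$ and $L^{-N}=\delta^{a^2/85}\ge\delta^{1/20}$. So all of these distances are at least $c\,\delta^{21/20+12/a}$. Since $21/20<3/a$, this exceeds $3\delta'$ for large $N$.

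\medskip\noindent\underline{Part 2:} We find two small rotations which align the unstable and stable directions. Put $\Gamma:=\frac12\Theta_N$, and apply the reversing property to the vector tangent to $W^s(O)$ at $z$. We get $0\le i<j\le N$ such that the normalized derivative $P$ of $g^{j-i}$ at $z_i$ satisfies $|Ps|\ge\Gamma$. Here $s$ is the unit stable vector at $z_i$. Let $u$ be the unit unstable vector at $z_i$.

Let $e$ be the direction most contracted by $P$, and let $e'$ be the image of the most expanded direction. A direction at angle $\theta$ from $e$ is mapped within angle $C/(\theta\|P\|^2)$ of $e'$. The angle between $s$ and $e$ is at least $(\Gamma-1)/\|P\|$, so $Ps$ is within angle $C/\Gamma$ of $e'$.

Choose a rotation $Q$ of angle at most $2/\Gamma$ such that $Qu$ is at angle at least $1/\Gamma$ from $e$. As $\|P\|\ge\Gamma$, the vector $PQu$ is also within angle $C/\Gamma$ of $e'$. So there is a rotation $Q'$ of angle at most $C/\Gamma$ such that $Q'PQu$ is parallel to $Ps$.

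\medskip\noindent\underline{Part 3:} We realize the rotations. Put
$$h'(x):=x+\chi\Big(\frac{x-z_i}{\delta'}\Big)(Q-I)(x-z_i)+\chi\Big(\frac{x-z_j}{\delta'}\Big)(Q'-I)(x-z_j),\qquad g':=g\circ h' .$$
On each of the two discs which support $h'$, the map $g$ equals $f$ composed with a translation. Therefore
$$\|g'-g\|_{1+\alpha}\le C\,\Gamma^{-1}(\delta')^{-\alpha}\le C\,L^{-aN/80+1275\alpha N/a^3}.$$
This tends to zero as $N\to\infty$, because $\alpha<10^{-6}a^4$.

By Part 1, $g'$ equals $g$ near $O$ and has the same orbit $(z_k)$. Its derivative along this orbit changes only at times $i$ and $j$. By Part 2, the iterates of $u$ under $Dg'$ tend to zero in both time directions. So $W^u(O)$ and $W^s(O)$ are tangent along this orbit.

The tangency may join $W^u(O_1)$ to $W^s(O_2)$ for two different orbits $O_1,O_2$ of $O$. In that case, by the inclination lemma, arcs of $W^u(O_2)$ converge smoothly to the tangent arc of $W^u(O_1)$. Their pasts avoid a fixed disc around the point of tangency. A $C^\infty$-small perturbation in this disc makes one of them tangent to $W^s(O_2)$.
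\end{proof}

\subsection{Creating a Sink}
We need a sink whose basin meets the unstable manifold, so we give the construction.

\begin{lemma}\label{sink}
Suppose that a saddle $p$ of a smooth map $g\in\D$ has a homoclinic tangency. Then $g$ is a limit in $\D$ of smooth maps for which the unstable manifold of the orbit of $p$ meets the basin of a sink.
\end{lemma}

\begin{proof}
After a $C^\infty$-small perturbation which keeps the tangency, the multipliers of $p$ are non-resonant. By Sternberg's theorem \cite{St}, there are smooth coordinates $(u,s)$ near $p$ in which
$$G(u,s):=g^q(u,s)=(\lambda_uu,\lambda_ss),\qquad 0<\lambda_s<1<\lambda_u,\quad\lambda_u\lambda_s<1 ,$$
where $q$ is twice the period. Choose points $(u_0,0)$ and $(0,s_0)=g^j(u_0,0)$ of the tangent orbit. Near $(0,s_0)$, the $g^j$-image of the $u$-axis is a graph $u=\psi(s)$ with $\psi(s_0)=\psi'(s_0)=0$.

Fix a small $\rho$. For large $n$ put $t:=\lambda_u^{-n}u_0$, and compose $g$ on the left with
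$$(u,s)\mapsto\Big(u+\chi\Big(\frac{(u,s-s_0)}{\rho}\Big)\big(t-\psi(s)\big),\ s\Big).$$
The $C^{1+\alpha}$ size of this change is $O(\rho^{1-\alpha}+|t|\rho^{-1-\alpha})$. It is as small as we like if we choose first $\rho$ and then $n$.

Let $T=(T_1,T_2)$ be the $j$-th iterate of the new map near $(u_0,0)$. There is an interval $I$ around $u_0$, independent of $n$, on which $T_1(u,0)=t$. So $T_1=t+O(|s|)$ and $\partial_uT_1=O(|s|)$ for $u\in I$, uniformly in $n$.

Consider the rectangle $V:=I\times[-C_0\lambda_s^n,C_0\lambda_s^n]$, where $C_0>\sup|T_2|$. During $j+qn$ iterates its points meet the support of the perturbation only at time $j$. So the $(j+qn)$-th iterate on $V$ is
$$G^n\circ T=\big(u_0+O(\lambda_u^n\lambda_s^n),\ \lambda_s^nT_2\big),$$
which maps $V$ into its interior. In the coordinates $(u,(\lambda_u/\lambda_s)^{n/2}s)$, all entries of its derivative are $O((\lambda_u\lambda_s)^{n/2})$. Hence it is a contraction, and $V$ lies in the basin of a sink. The segment $I\times\{0\}\subset V$ lies in the local unstable manifold of $p$, which was not perturbed.
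\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{closed}, $f$ satisfies the measured leaf condition with $\Lambda=\supp\mu$. Theorem \ref{tangency} gives (1). Lemma \ref{sink} then gives a nearby map for which $W^u(O)$ meets the basin of a sink, and this is a $C^1$-open condition.

Suppose that such a map had an SRB measure related to $O$. By the inclination lemma, almost every unstable manifold would have an iterate which meets the basin. The conditional measures charge every unstable arc, so the basin would have positive measure. This is impossible for an ergodic measure with a positive exponent.
\end{proof}

\section{Generic Diffeomorphisms}\label{sec:gen}

We use the following theorem of Pujals and Sambarino \cite[Theorem B]{PS}. \emph{Let $\Lambda$ be a compact invariant set of a $C^2$ surface diffeomorphism. Suppose that $\Lambda$ has a dominated splitting and that all periodic points in $\Lambda$ are hyperbolic saddles. Then $\Lambda$ is the union of a hyperbolic set and finitely many normally hyperbolic periodic circles which carry irrational rotations.} It applies here because a smooth embedding of $S$ extends to a diffeomorphism of the sphere.

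\begin{proof}[Proof of Theorem \ref{B}]
Fix a member of the family in Proposition \ref{closed}, with its relatively closed set $F\subset U$. Let $\mathcal G$ be the set of maps in $\inte F$ for which $\overline{W^u(O)}$ is a uniformly hyperbolic attractor. It is open, by the structural stability of hyperbolic attractors. We show that it is dense in $\inte F$.

Smooth maps whose periodic points are all hyperbolic are dense in $\inte F$. Let $g$ be one of them, and let $\Lambda=\overline{W^u(O)}$ as in Corollary \ref{structure}.

If $\Lambda$ had no dominated splitting, then Theorem \ref{tangency} and Lemma \ref{sink} would give a map in $\inte F$ for which $W^u(O)$ meets the basin of a sink. This contradicts Corollary \ref{structure} for that map. So $\Lambda$ has a dominated splitting.

Since area is contracted, there are no sources, and every normally hyperbolic circle with an irrational rotation is attracting. Since $W^s(O)$ is dense in $\Lambda$, the set $\Lambda$ contains no sink and no such circle. By the theorem just quoted, $\Lambda$ is hyperbolic. As the closure of $W^u(O)$, it contains the local unstable manifolds of all its points, so it is an attractor. Thus $g\in\mathcal G$.

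It follows that $F\setminus\mathcal G$ is nowhere dense. Let $f$ lie outside the union of these countably many sets, and let $\mu$ be an enclosed SRB measure of $f$. By Proposition \ref{closed}(2), $f$ lies in some $F$ with this $\mu$, and hence in the corresponding $\mathcal G$. By Corollary \ref{structure}, $\supp\mu=\overline{W^u(O)}$, which is a uniformly hyperbolic attractor.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
By Theorems \ref{A} and \ref{B}, it is enough to show that the support $\Lambda$ of an enclosed SRB measure has no dominated splitting when $S$ is a disc.

Suppose that $E\oplus F$ is one. Then $W^u(O)$ is tangent to $F$, and $W^s(O)$ is tangent to $E$ at points of $\Lambda$. By Corollary \ref{structure} these manifolds meet outside $O$, and they do so transversally. By the inclination lemma, some $p\in O$ has a homoclinic point. So an arc of $W^u(p)$ and an arc of the local stable manifold of $p$ bound a disc $Y$, and $Y\subset S$ because $S$ is a disc.

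Let $n\to\infty$ along multiples of the period of $p$. The unstable side of $f^n(Y)$ lies in $\Lambda$, its stable side shrinks to $p$, and its area tends to zero. So $f^n(Y)$ eventually lies in any given neighborhood of $\Lambda$.

On a small such neighborhood, choose a line field which approximates $E$, is transverse to $F$ on $\Lambda$, and is tangent to the local stable manifold of $p$ near $p$. This field has no singularity on the disc $f^n(Y)$. Yet the boundary of that disc consists of one integral arc and one transverse arc. This contradicts the Poincar\'e--Bendixson theorem.
\end{proof}

\end{document}
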